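\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Lg}{\mathcal{L}_g}
\newcommand{\Pg}{\mathcal{P}_g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Symp}{\mathrm{Sp}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\covol}{\operatorname{covol}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tp}[1]{{}^{t}#1}

\begin{document}
\title{Sharp Vanishing Bounds for Siegel Modular Forms of Large Degree}
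\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal constants in Siegel's finiteness theorem asymptotically for large degree. Every non-zero Siegel modular form of degree $g$ and weight $k$ has a non-zero Fourier coefficient whose index has trace at most $(1+o(1))e^{-7/4}(g/2\pi)^{5/2}k$, and the constant is best possible. We also obtain the sharp bound for the determinant of the index and the true order of the bound for its dyadic trace. All three follow from a mean value inequality over the space of lattices.
\end{abstract}
\maketitle

\section{Introduction}
A Siegel modular form of given degree and weight is determined by finitely many of its Fourier coefficients. This theorem of Siegel \cite{Sie39} is the standard tool for bounding spaces of modular forms and for verifying identities between them. In this paper we find out how far into the Fourier expansion one has to go when the degree is large.

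\subsection{Results}
Let $f(\tau)=\sum_T a(T)e^{2\pi i\tr(T\tau)}$ be a non-zero modular form of weight $k>0$ for $\Gamma_g=\Symp_{2g}(\Z)$. If $\phi$ is a homogeneous function of degree one on positive semi-definite matrices, we put
$$c_g(\phi)=\sup_f\ \frac1k\inf_{a(T)\neq0}\phi(T),$$
where $f$ runs over all such forms of all weights. Thus, the coefficients with $\phi(T)\le ck$ determine every form if $c>c_g(\phi)$, and they fail to do so if $c<c_g(\phi)$. The problem is to find $c_g(\phi)$ for the classical choices of $\phi$.

For the minimum $m(T)=\min_{x\in\Z^g\setminus\{0\}}\tp{x}Tx$, the constant $c_g(m)$ is the inverse of the slope of the moduli space $\Ag$. It was bounded from above by Eichler \cite{Eic75} and from below by Tai's method \cite{Tai82}, and Bakker and Grushevsky \cite{BG26} have recently determined it asymptotically up to a factor $2$. However, a bound for $m(T)$ leaves infinitely many classes of indices. A finite test for cusp forms comes from the trace, the determinant, or the dyadic trace $w(T)=\inf_{Y>0}\tr(TY)/m(Y)$ of Poor and Yuen \cite{PY00}. To our knowledge, even the order of growth of $c_g(\phi)$ was unknown in these three cases.

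We write $d=g(g+1)/2$, $\xi_1=1$, $\xi_l=\pi^{-l/2}\Gamma(l/2)\zeta(l)$ for $l\ge2$, and
\begin{equation}\label{defdelta}
\delta_g=\frac1{4\pi}\left((g+1)\prod_{l=1}^g\frac{\xi_{2l}}{\xi_l}\right)^{1/d}\sim\frac{\sqrt g}{(2\pi)^{3/2}e^{3/4}}.
\end{equation}
Let $\Lg$ be the space of $\GL_g(\Z)$-classes of positive definite real matrices of determinant $1$, and let $\nu$ be its invariant probability measure. Our main result is the following inequality.

\begin{Thm}\label{main}
There is an absolute constant $C_0$ such that, for all sufficiently large $g$, any non-zero modular form of degree $g$ and weight $k>0$ satisfies
$$\int_{\Lg}\min_{a(T)\neq0}\tr(TY)\,d\nu(Y)\le (C_0g^6)^{1/d}\,g\,\delta_g\,k.$$
The factor $(C_0g^6)^{1/d}=1+O(g^{-2}\log g)$ cannot be replaced by a number smaller than $1$.
\end{Thm}

The first application concerns the determinant.

\begin{Cor}\label{cordet}
For all sufficiently large $g$ we have
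$$\delta_g\le c_g({\det}^{1/g})\le (C_0g^6)^{1/d}\delta_g.$$
For fixed $g$ and even $k\to\infty$, the space $S_k$ of cusp forms is determined by the first $(C_0g^6+o(1))\dim S_k$ classes of Fourier coefficients, ordered by determinant.
\end{Cor}

In particular, the optimal bound for $\det T$ itself is $(1+o(1))(\delta_gk)^g$. The best earlier estimate we know is $c_g(w)\le g/(2\sqrt3\pi)$, due to Poor and Yuen \cite{PY00}. It gives $c_g(\det^{1/g})\le\gamma_g/(2\sqrt3\pi)$, where $\gamma_g\asymp g$ is Hermite's constant. That bound for the determinant requires $g^{g^2/4+o(g^2)}\dim S_k$ classes. For the dyadic trace we lower the order from $g$ to $\sqrt g$.

\begin{Cor}\label{cordyadic}
We have $\frac{g}{\gamma_g}\delta_g\le c_g(w)\le(2\pi e+o(1))\delta_g$. Hence, $c_g(w)\asymp\sqrt g$.
\end{Cor}

Siegel's original theorem is about the trace. The explicit form of his bound has the size $g^{g+o(g)}k$, see \cite{PY00}. Richter and Westerholt-Raum \cite{RW15} proved the bound $(4/3)^gk/16$ for the diagonal entries of $T$, and transference theorems turn the estimate of Poor and Yuen into some polynomial bound. We find the exact exponent and the exact constant.

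\begin{Thm}\label{thmtrace}
As $g\to\infty$, we have
$$c_g(\tr)\sim e^{-7/4}\left(\frac g{2\pi}\right)^{5/2}.$$
\end{Thm}

All lower bounds above already hold for cusp forms. Unlike the theorem in \cite{RW15}, our upper bounds concern forms with complex coefficients only, and we make no claim about congruences.

Two ingredients of the proof may be of use elsewhere. Let $\mu$ be the invariant probability measure on $\Ag=\Gamma_g\backslash\HH_g$, and let $\|f\|=\det(\Im\tau)^{k/2}|f|$ be the Petersson norm. The first ingredient is a bound for the fluctuation of $\log\|f\|$ which does not depend on the degree.

\begin{Thm}\label{thmmoment}
Let $g$ be sufficiently large. For any non-zero modular form $f$ of weight $k>0$ the integral $H(f)=\int_{\Ag}\log\|f\|\,d\mu$ is finite, and
$$\int_{\Ag}\bigl|\log\|f\|-H(f)\bigr|^4d\mu\le C_1k^4$$
with an absolute constant $C_1$.
\end{Thm}

The second one is an equidistribution result at the sharp threshold, see Proposition \ref{equi}. It has the following consequence for reduction theory.

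\begin{Cor}\label{cordomain}
Outside a set of $\mu$-measure $O(g^{-2/3})$, the points $\tau$ of Siegel's fundamental domain satisfy
$$\det(\Im\tau)=(4\pi\delta_g)^{-g}\left(1+O(g^{-1}\log g)\right).$$
\end{Cor}

\subsection{Main ideas of the proof}
The lower bounds come from linear algebra, as in Tai's work \cite{Tai82}. Indeed, $\delta_g$ is the value for which the number of classes with $\det(T)^{1/g}\le\delta_gk$ is asymptotic to $\dim S_k$. The work lies in showing that nothing better is possible.

\paragraph{Averages instead of maxima.}
The arguments of Siegel, Eichler and Poor--Yuen apply the maximum principle at a point where $\|f\|$ is largest. Nothing is known about this point, so they need reduction theory in the worst case. We work instead with the average of $\log\|f\|$ over the region $\det(\Im\tau)\ge R^{-2}$ modulo the Siegel parabolic subgroup. If all indices of $f$ are large, convexity forces this average to drop when $R$ decreases.

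On the other hand, the average is the integral of $\log\|f\|$ over $\Ag$ against the normalised number of Lagrangian sublattices of covolume at most $R$ in the period lattice. We prove that this number is concentrated around its mean as soon as the mean is large. By Theorem \ref{thmmoment} the average is then almost equal to $H(f)$, and it cannot drop. The mean equals $1$ precisely for $R^{2/g}=4\pi\delta_g$, which explains why the upper and the lower bounds meet.

\paragraph{The two analytic estimates.}
For Theorem \ref{thmmoment} we restrict $\log\|f\|$ to holomorphic discs of large but fixed rank. Potential theory on the disc compares its values at different points. These values are nearly independent by the bounds of Howe \cite{How82} and Oh \cite{Oh02} for matrix coefficients.

For the Lagrangian sublattices we compute a second moment from the constant term of an incomplete Eisenstein series. Kelmer and Yu \cite{KY21} used this method to count vectors in symplectic lattices. In our case one term diverges, so we truncate it and obtain an estimate in $L^{4/3}$. For the integrability of such counting functions on a fixed group we refer to \cite{Pfi25}.

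\paragraph{The trace.}
To deduce Theorem \ref{thmtrace} we show that a random lattice has many short bases, and that their vectors have no preferred direction. The first $g-2$ basis vectors are chosen one at a time using Rogers' formula. The last two need a separate argument, since $g$ typical short vectors generate a sublattice of very large index.

\subsection{Overview}
Section \ref{secinv} fixes the notation, recalls some volume formulas and gives the lower bounds. In Section \ref{secint} we study integrals of $\log\|f\|$ and prove Theorem \ref{thmmoment}. Section \ref{seclag} is devoted to Lagrangian sublattices and ends with Corollary \ref{cordomain}. We combine these results in Section \ref{secmain} to obtain Theorem \ref{main} and Corollaries \ref{cordet} and \ref{cordyadic}. The last section treats short bases and Theorem \ref{thmtrace}.

\section{Invariants}\label{secinv}
In this section we collect the classical formulas that we need. We assume $g\ge2$. Constants implied by $O$ and $\ll$ are absolute unless a subscript says otherwise.

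\subsection{Invariants of modular forms}
We write $A[B]=\tp{B}AB$. Let $\Pg$ be the cone of positive definite real $g\times g$ matrices, and write $\tau=X+iY$ for points of $\HH_g$. On symmetric matrices we use the Lebesgue measure $dY=\prod_{a\le b}dy_{ab}$, and $A\le B$ means that $B-A$ is positive semi-definite.

The support of a modular form $f\neq0$ is the set of half-integral matrices $T\ge0$ with $a(T)\ne0$. It is stable under $T\mapsto T[U]$ for $U\in\GL_g(\Z)$. Hence,
$$h_f(Y)=\min_{a(T)\neq0}\tr(TY)$$
is a non-negative $\GL_g(\Z)$-invariant function on $\Pg$, homogeneous of degree one. We set $W(f)=\int_{\Lg}h_f\,d\nu$.

\subsection{Volumes}
Minkowski \cite{Min05} and Siegel \cite{Sie43} computed
\begin{align}
\int_{\{Y\in\Pg\,:\,\det Y\le R^2\}/\GL_g(\Z)}dY&=\frac{2R^{g+1}}{g+1}\prod_{l=1}^g\xi_l,\label{volmin}\\
\int_{\Gamma_g\backslash\HH_g}\frac{dX\,dY}{\det(Y)^{g+1}}&=2\prod_{l=1}^g\xi_{2l}.\label{volsie}
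\end{align}
We abbreviate
\begin{equation}\label{defV}
\kappa_j=\prod_{l=1}^j\frac{\xi_l}{\xi_{2l}},\qquad V(R)=\frac{\kappa_gR^{g+1}}{g+1}=\left(\frac{R^{2/g}}{4\pi\delta_g}\right)^d.
\end{equation}

Let $\mathcal Q_j$ be a set of representatives of the primitive matrices $Q\in\Z^{g\times j}$ modulo $\GL_j(\Z)$. For $1\le j\le g-1$ and measurable $F\ge0$, the mean value formula for sublattices \cite{Thu98}, \cite{Kim22} states
\begin{equation}\label{sublattice}
\int_{\Lg}\sum_{Q\in\mathcal Q_j}F\left(\sqrt{\det Y[Q]}\right)d\nu(Y)=\beta_j\int_0^\infty F(v)v^{g-1}dv,
\end{equation}
where $\beta_j=\prod_{l=1}^j\xi_l/\xi_{g+1-l}$. In particular, $\beta_1=\beta_{g-1}=1/\xi_g$.

Stirling's formula gives $\log\xi_l=\frac l2\log\frac l{2\pi e}+O(\log2l)$. It follows that
\begin{equation}\label{stirling}
\xi_l=g^{l/2}e^{O(g)}\qquad(1\le l\le2g).
\end{equation}
It also follows that $-\log\kappa_g=\frac{g^2}4\log\frac{2g}{\pi e^{3/2}}+O(g\log g)$, which proves the asymptotic formula in (\ref{defdelta}).

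\subsection{Lower bounds}\label{seclower}
Fix $g$ and let $k\to\infty$ through even integers. The proportionality theorem \cite{Mum77}, see also \cite{Tai82}, yields
\begin{equation}\label{dimension}
\dim S_k\sim2^{g(g-1)/2}\left(\frac k{4\pi}\right)^d2\prod_{l=1}^g\xi_{2l}=2^{g(g-1)/2}(\delta_gk)^d\frac2{g+1}\prod_{l=1}^g\xi_l.
\end{equation}

\begin{Lem}\label{classes}
For fixed $g$ and $x>0$, the number of classes of positive definite half-integral matrices with $\det(T)^{1/g}\le xk$ is asymptotic to $(x/\delta_g)^d\dim S_k$.
\end{Lem}
\begin{proof}
We recall Minkowski's argument. Put $N=(xk)^g$. A reduced matrix with $\det T\le N$ satisfies $1\le t_{11}\le\dots\le t_{gg}$, $|2t_{ab}|\le t_{aa}$ for $a<b$, and $\prod_a t_{aa}\ll_gN$. By induction on $g$, the number of half-integral matrices with these properties and with $t_{11}\le\varepsilon N^{1/g}$ is
$$\ll_g\sum_{1\le t\le\varepsilon N^{1/g}}t^{g-1}(N/t)^{g/2}\ll_g\varepsilon^{g/2}N^{(g+1)/2}.$$
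The remaining reduced matrices lie in the dilate by $N^{1/g}$ of a bounded Jordan measurable set. Since half-integral matrices form a lattice of covolume $2^{-g(g-1)/2}$, the lemma follows from (\ref{volmin}) and (\ref{dimension}) as $\varepsilon\to0$.
\end{proof}

\begin{Pro}\label{lower}
We have $c_g(\det^{1/g})\ge\delta_g$ and
$$c_g(\tr)\ge\frac{g^2\delta_g}{2\pi e}\left(1+O(g^{-1}\log g)\right).$$
Both bounds remain true if the supremum is taken over cusp forms only.
\end{Pro}
\begin{proof}
For even $k$ the coefficient $a(T)$ depends only on the class of $T$. If $x<\delta_g$ and $k$ is large, Lemma \ref{classes} provides a non-zero cusp form with $a(T)=0$ for all $T$ with $\det(T)^{1/g}\le xk$. This proves the first bound.

The set $\{T\in\Pg:\tr T\le1\}$ has volume
$$\frac1{d!}\int_{\Pg}e^{-\tr T}dT=\frac{\pi^{g(g-1)/4}}{d!}\prod_{l=2}^{g+1}\Gamma(l/2)=\left(\frac{\pi e}d\right)^de^{O(g\log g)}\prod_{l=1}^g\xi_l.$$
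By (\ref{dimension}), the number of half-integral $T>0$ with $\tr T\le xk$, divided by $\dim S_k$, therefore tends to $(\pi ex/(d\delta_g))^de^{O(g\log g)}$. We have $c_g(\tr)\ge x$ whenever this limit is less than $1$.
\end{proof}

\section{Integrals}\label{secint}
We study the integrals of $\log\|f\|$, first over real tori and then over $\Ag$. Throughout this section $f$ is a non-zero modular form of weight $k>0$.

\subsection{Integrals over tori}
For $Y\in\Pg$ we define
$$H(f,Y)=\int_{\Sym_g(\R/\Z)}\log\|f\|(X+iY)\,dX.$$

\begin{Lem}\label{convex}
For all $s\ge1$ we have
$$2\pi(s-1)h_f(Y)\le\tfrac{kg}2\log s+H(f,Y)-H(f,sY).$$
\end{Lem}
\begin{proof}
We use the standard convexity of such means, see \cite{Ron74}. The integral $\int\log|f(X+zY)|\,dX$ is a subharmonic function of $z$ in the upper half-plane. It depends only on $s=\Im z$ and it is not identically $-\infty$. Hence, it is a finite convex function $p(s)$. For $s\ge1$ we have
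$$|f(X+isY)|\le e^{-2\pi(s-1)h_f(Y)}\sum_T|a(T)|e^{-2\pi\tr(TY)}.$$
Thus, the convex function $p(s)+2\pi sh_f(Y)$ is bounded above on $[1,\infty)$, so it is non-increasing. Finally, $H(f,sY)=p(s)+\frac k2\log\det(sY)$.
\end{proof}

\subsection{Holomorphic discs}
Let $G=\Symp_{2g}(\R)$, let $K$ be the stabiliser of $i1_g$, and let $dx$ be the invariant probability measure on $\Gamma_g\backslash G$. For an integer $1\le r\le g$ and $|z|<1$ we put
$$\tau(z)=\operatorname{diag}\left(i\tfrac{1+z}{1-z}1_r,\ i1_{g-r}\right).$$
The points $\tau(z)$ with given $|z|$ lie in one $K$-orbit. For each $z$, the map $x\mapsto x\tau(z)$ sends $dx$ to $\mu$.

Suppose that a unitary representation of $G$ has no non-zero invariant vector. By \cite{How82} and \cite[Theorem 1.1]{Oh02}, its matrix coefficients for $K$-invariant unit vectors at $\operatorname{diag}(t_1,\dots,t_g,t_1^{-1},\dots,t_g^{-1})$, $t_l\ge1$, are bounded by $\prod_l\Xi(t_l^2)$. Here $\Xi$ is the Harish-Chandra function of $\mathrm{PGL}_2(\R)$, which decreases strictly from $\Xi(1)=1$. We apply this to the functions of mean zero in $L^2(\Gamma_g\backslash G)$. With $\eta=\Xi(5/3)^r$ we obtain, for $|z|\ge1/4$ and $F_1,F_2\in L^2(\mu)$,
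\begin{equation}\label{mixing}
\left|\int F_1(x\tau(0))F_2(x\tau(z))\,dx-\int F_1\,d\mu\int F_2\,d\mu\right|\le\eta\|F_1\|_2\|F_2\|_2.
\end{equation}

We also need a weak Harnack inequality. We write $\langle\cdot\rangle_t$ for the mean over the circle $|z|=t$, and $\varphi_\pm=\max(\pm\varphi,0)$.

\begin{Lem}\label{harnack}
Any continuous subharmonic function $\varphi$ on the unit disc satisfies
$$\langle\varphi^4\rangle_{1/4}\ll\varphi_-(0)^2\varphi_-(1/4)^2+\langle\varphi_+^4\rangle_{1/2}.$$
\end{Lem}
\begin{proof}
Let $h$ be the Poisson integral of $\varphi_+$ on the disc $|z|<1/2$. Then $0\le h\ll\langle\varphi_+\rangle_{1/2}$ for $|z|\le1/4$, and $v=h-\varphi$ is non-negative and superharmonic. We claim that $\langle v^4\rangle_{1/4}^{1/4}\ll v(z_0)$ for $z_0\in\{0,1/4\}$.

By the Riesz decomposition and Minkowski's inequality, it suffices to prove this for non-negative harmonic functions and for Green functions of the disc, uniformly in the pole $z_1$. For harmonic functions and for $|z_1|>3/8$, it is Harnack's inequality on $|z|<3/8$. For $|z_1|\le3/8$, the left side is bounded above and the right side is bounded below by positive constants. This proves the claim.

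Since $v(z_0)\le h(z_0)+\varphi_-(z_0)$, we get $\langle\varphi^4\rangle_{1/4}\ll\varphi_-(z_0)^4+\langle\varphi_+^4\rangle_{1/2}$. We choose $z_0$ so that $\varphi_-(z_0)$ is the smaller of the two values.
\end{proof}

\subsection{Integrals over the moduli space}
We can now bound the fourth moment.

\begin{proof}[Proof of Theorem \ref{thmmoment}]
For $M>0$ put $u_M=\max(k^{-1}\log\|f\|,-M)$. On Siegel's fundamental domain $f$ is bounded and $\log\det Y$ has moments of all orders. Hence, $u_M\in L^4(\mu)$. Let
$$u=u_M-\int u_M\,d\mu,\qquad n=\|u\|_4,\qquad p=\|u_+\|_4.$$
We show that $n\ll1$. For $x\in G$ the function
$$\varphi_x(z)=u(x\tau(z))-\tfrac r2\log(1-|z|^2)$$
is continuous and subharmonic. Indeed, $\|f\|(x\tau(z))$ is the product of $(1-|z|^2)^{rk/2}$ and the absolute value of a holomorphic function, and $-\log(1-|z|^2)$ is subharmonic. For $|z|\le1/2$ we have $0\le\varphi_x(z)-u(x\tau(z))\le r$.

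First we bound $p$. Define an operator $A$ on functions on $\Ag$ by
$$AF(x\tau(0))=\int_KF(xy\tau(1/2))\,dy.$$
Averaging the inequality $\varphi_{xy}(0)\le\langle\varphi_{xy}\rangle_{1/2}$ over $y\in K$ gives $u\le Au+r$. The operator $F\mapsto AF-\int F\,d\mu$ has norm at most $\eta$ on $L^2$ by (\ref{mixing}), and at most $2$ on $L^\infty$. The Riesz--Thorin theorem yields
\begin{equation}\label{positivepart}
p\le\sqrt{2\eta}\,n+r.
\end{equation}

Next, we apply Lemma \ref{harnack} to $\varphi_x$ and integrate over $x$. Using (\ref{mixing}) for $F_1=F_2=u_-^2$, we find
$$n^4\ll\|u_-\|_2^4+\eta n^4+p^4+r^4.$$
As $u$ has mean zero, $\|u_-\|_1=\|u_+\|_1\le p$. H\"older's inequality gives $\|u_-\|_2\le p^{1/3}n^{2/3}$. If $n>0$, we conclude from $p\le n$ and (\ref{positivepart}) that
$$1\ll\left(\sqrt{2\eta}+r/n\right)^{4/3}+\eta+(r/n)^4.$$
The implied constant is independent of $r$, and $\eta\to0$ as $r\to\infty$. We fix $r$ to be a sufficiently large absolute constant. Then $r/n\gg1$, so $n\ll1$ for all $g\ge r$.

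By Chebyshev's inequality, the mean of $u_M$ is at least a median of $k^{-1}\log\|f\|$ minus a constant. Thus, it stays bounded as $M\to\infty$. The theorem follows by monotone convergence and Fatou's lemma.
\end{proof}

\section{Lagrangian sublattices}\label{seclag}
In this section we prove that the region $\det Y\ge R^{-2}$ is equidistributed in $\Ag$ once $V(R)$ is large.

\subsection{Unfolding}
Let $\Gamma_\infty\subseteq\Gamma_g$ be the subgroup of matrices $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ with $C=0$. We put $\rho(\tau)=\det(Y)^{-1/2}$ and
$$N_R(\tau)=\#\{\gamma\in\Gamma_\infty\backslash\Gamma_g:\rho(\gamma\tau)\le R\}.$$
This is the number of primitive Lagrangian sublattices of covolume at most $R$ in the period lattice of $\tau$. We write $Y=\rho^{-2/g}Y_0$ and call the class of $Y_0$ in $\Lg$ the shape of $\tau$.

Let $\mu_R$ be the probability measure on $\Gamma_\infty\backslash\HH_g$ for which $X$ is uniform modulo $\Sym_g(\Z)$, the shape has law $\nu$, and $\rho$ has density $(g+1)\rho^gR^{-g-1}$ on $(0,R]$, all three being independent. The substitution $Y\mapsto Y^{-1}$ turns $\det(Y)^{-g-1}dY$ into $dY$. Hence, (\ref{volmin}) and (\ref{volsie}) give, for any $\Gamma_\infty$-invariant measurable $F\ge0$,
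\begin{equation}\label{unfold}
\int_{\Ag}\sum_{\substack{\gamma\in\Gamma_\infty\backslash\Gamma_g\\ \rho(\gamma\tau)\le R}}F(\gamma\tau)\,d\mu(\tau)=V(R)\int F\,d\mu_R.
\end{equation}
In particular, the mean of $N_R$ is $V(R)$.

\subsection{The constant term}
For $S\in\Sym_j(\Q)$ let $\den(S)$ be the product of the denominators of its elementary divisors. The cosets in $\Gamma_\infty\backslash\Gamma_g$ for which $C$ has rank $j\ge1$ correspond bijectively to the pairs $(Q,S)\in\mathcal Q_j\times\Sym_j(\Q)$, and
$$\rho(\gamma\tau)/\rho(\tau)=|\det(C\tau+D)|=\den(S)\,|\det(\tau[Q]+S)|,$$
see \cite[\S11]{Maa71}. The map $X\mapsto X[Q]$ is a surjective homomorphism of tori. We unfold the sum over $S$ and rescale by $Y[Q]^{1/2}$. For $\rho\le R$ this gives
\begin{equation}\label{constantterm}
\int_{\Sym_g(\R/\Z)}N_R(X+iY)\,dX=1+\sum_{j=1}^gn_j(Y),
\end{equation}
where, with $v_Q=\sqrt{\det Y[Q]}$,
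\begin{align*}
n_j(Y)&=\sum_{Q\in\mathcal Q_j}v_Q^{j+1}\,\Phi_j\left(\frac R{\rho v_Q^2}\right),\\
\Phi_j(t)&=\int_{\Sym_j(\R)}M_j\left(\frac t{|\det(X+i1_j)|}\right)dX,\\
M_j(t)&=\#\{S\in\Sym_j(\Q/\Z):\den(S)\le t\}.
\end{align*}

\begin{Lem}\label{Phi}
We have $\Phi_j(t)=0$ for $t<1$. For all $j\ge1$ and $t>0$ we have $\Phi_j(t)\ll\kappa_jt^{j+1}$ and
$$\left|\Phi_j(t)-\frac{\kappa_jt^{j+1}}{j+1}\right|\le e^{O(j)}\kappa_jt^{j+1/2}.$$
\end{Lem}
\begin{proof}
The first assertion holds because $|\det(X+i1_j)|\ge1$. The Siegel series of the zero matrix \cite{Kit84} is
$$\sum_{S\in\Sym_j(\Q/\Z)}\den(S)^{-s}=\zeta(s-j)b(s),\qquad b(s)=\frac1{\zeta(s)}\prod_{l=1}^{j-1}\frac{\zeta(2s-j-l)}{\zeta(2s-2l)}.$$
Write $b(s)=\sum_n b_nn^{-s}$. Since $\prod_{l\ge2}\zeta(l)$ converges, we have $\sum_n|b_n|n^{-j-1/2}\ll1$ and $b(j+1)\asymp1$, uniformly in $j$. For all $y>0$, the sum $\sum_{1\le m\le y}m^j$ is at most $y^{j+1}$, and it differs from $y^{j+1}/(j+1)$ by at most $\min(y^j,y^{j+1})\le y^{j+1/2}$. Therefore,
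\begin{equation}\label{Mj}
M_j(t)\ll t^{j+1},\qquad M_j(t)=\frac{b(j+1)}{j+1}t^{j+1}+O(t^{j+1/2}).
\end{equation}

For $s>j$, Hua \cite[Theorem 2.1.1]{Hua63} evaluated $I(s)=\int|\det(X+i1_j)|^{-s}dX$ as
$$I(s)=\pi^{j(j+1)/4}\frac{\Gamma((s-j)/2)}{\Gamma(s/2)}\prod_{l=1}^{j-1}\frac{\Gamma(s-(j+l)/2)}{\Gamma(s-l)}.$$
It follows that
$$b(j+1)I(j+1)=\frac1{\xi_{j+1}}\prod_{l=1}^{j-1}\frac{\xi_{j+2-l}}{\xi_{2j+2-2l}}=\kappa_j.$$
Moreover, $\Gamma(x-\frac12)/\Gamma(x)\asymp x^{-1/2}$ for $x\ge1$ shows that $I(j+\frac12)\le e^{O(j)}I(j+1)$. We obtain the lemma by inserting (\ref{Mj}) into the definition of $\Phi_j$.
\end{proof}

The terms of intermediate rank will be controlled by the next estimate.

\begin{Lem}\label{middle}
Let $g$ be sufficiently large and $1\le V(R)\le g^7$. Then $R=g^{g/4}e^{O(g)}$, and $\kappa_j\beta_jR^j\le g^{-g/9}$ for $1\le j\le g-1$.
\end{Lem}
\begin{proof}
The size of $R$ follows from (\ref{defV}) and (\ref{defdelta}). We have $\kappa_j\beta_jR^j=q_1\cdots q_j$, where by (\ref{stirling})
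$$q_l=\frac{R\,\xi_l^2}{\xi_{2l}\,\xi_{g+1-l}}=g^{(2l-g)/4}e^{O(g)}\qquad(1\le l\le g).$$
Thus, $q_1\cdots q_j=(g^{-(g-j-1)/4}e^{O(g)})^j$, which suffices for $j\le g/2$. For $j>g/2$ we use $q_1\cdots q_g=\kappa_gR^g=(g+1)V(R)/R\le1$. It gives
$$q_1\cdots q_j\le(q_{j+1}\cdots q_g)^{-1}=\left(g^{-(j+1)/4}e^{O(g)}\right)^{g-j},$$
and the lemma follows.
\end{proof}

\subsection{Equidistribution}
We come to the main estimate of this section.

\begin{Pro}\label{equi}
If $g$ is sufficiently large and $1\le V(R)\le g^7$, then
$$\left\|\frac{N_R}{V(R)}-1\right\|_{L^{4/3}(\mu)}\le\frac2{\sqrt{V(R)}}.$$
\end{Pro}
\begin{proof}
We write $V=V(R)$ and $\theta=g^{-g/10}$. For $0<\varepsilon\le1$ let $\mathcal L^\varepsilon\subseteq\Lg$ be the set of shapes with $\det Y_0[Q]\ge\varepsilon^2$ for all $Q\in\mathcal Q_{g-1}$. These sets exhaust $\Lg$. By (\ref{sublattice}), the complement of $\mathcal L^\varepsilon$ has measure at most $\varepsilon^g/(g\xi_g)\le\theta\varepsilon$.

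Let $N^\varepsilon(\tau)$ count those cosets in $N_R(\tau)$ for which $\gamma\tau$ has shape in $\mathcal L^\varepsilon$. From (\ref{unfold}), (\ref{constantterm}) and $N^\varepsilon\le N_R$ we get
\begin{gather}
1-\theta\varepsilon\le\int\frac{N^\varepsilon}V\,d\mu\le1,\label{firstmoment}\\
\int\left(\frac{N^\varepsilon}V\right)^2d\mu\le\frac1V+\frac1V\sum_{j=1}^g\int_{Y_0\in\mathcal L^\varepsilon}n_j\,d\mu_R.\label{secondmoment}
\end{gather}
We will use that $\int(R/\rho)^ad\mu_R\le2$ for $0\le a\le(g+1)/2$.

For $j=g$ there is only one $Q$, and $v_Q=1/\rho$. By Lemma \ref{Phi},
$$n_g=\rho^{-g-1}\Phi_g(R\rho)\le V\left(1+e^{O(g)}(R\rho)^{-1/2}\right).$$
Hence, its integral is at most $V(1+e^{O(g)}/R)$.

For $j<g$ we first fix $\rho$. Since $v_Q=\rho^{-j/g}\sqrt{\det Y_0[Q]}$, Lemma \ref{Phi} and (\ref{sublattice}) give
$$\int_{\mathcal L^\varepsilon}n_j(\rho^{-2/g}Y_0)\,d\nu(Y_0)\ll\kappa_j\beta_jR^j\cdot\frac R\rho\int_{\varepsilon\rho^{-j/g}\le v\le\sqrt{R/\rho}}v^{g-j-2}dv.$$
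The last integral is at most $(R/\rho)^{(g-j-1)/2}$ if $j\le g-2$, and at most $\log(R/\varepsilon)$ if $j=g-1$. We integrate over $\rho$ and apply Lemma \ref{middle}. For large $g$, inequality (\ref{secondmoment}) becomes
\begin{equation}\label{truncated}
\int\left(\frac{N^\varepsilon}V\right)^2d\mu\le1+\frac1V+\theta\left(1+\log\frac1\varepsilon\right).
\end{equation}

For $\varepsilon=1$, (\ref{firstmoment}) and (\ref{truncated}) show $\|N^1/V-1\|_2^2\le1/V+3\theta$. It remains to remove the truncation. We have
$$\frac{N_R-N^1}V=\sum_{l\ge0}E_l,\qquad E_l=\frac{N^{e^{-l-1}}-N^{e^{-l}}}V\ge0.$$
By (\ref{firstmoment}) and (\ref{truncated}), $\|E_l\|_1\le\theta e^{-l}$ and $\|E_l\|_2^2\le l+4$. Since $\|E_l\|_{4/3}^2\le\|E_l\|_1\|E_l\|_2$, we obtain $\sum_l\|E_l\|_{4/3}\ll\sqrt\theta$. This proves the proposition, because $\theta V\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cordomain}]
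On the fundamental domain, $\rho(\tau)$ is minimal in its orbit. So $\rho(\tau)\le R$ is equivalent to $N_R(\tau)\ge1$. By Markov's inequality the set where $V(\rho(\tau))\le1/g$ has measure at most $1/g$. By Proposition \ref{equi} the set where $V(\rho(\tau))>g$ has measure $O(g^{-2/3})$. Finally, $V(\rho(\tau))=((4\pi\delta_g)^g\det Y)^{-(g+1)/2}$.
\end{proof}

\section{The mean value inequality}\label{secmain}
We now put the two preceding sections together, and we derive the bounds for the determinant and the dyadic trace.

\subsection{Main result}
\begin{proof}[Proof of Theorem \ref{main}]
Let $1\le V(R)\le g^7$. By (\ref{unfold}), H\"older's inequality, Theorem \ref{thmmoment} and Proposition \ref{equi}, the function $\log\|f\|$ is $\mu_R$-integrable and
\begin{equation}\label{average}
\begin{split}
\left|\int\log\|f\|\,d\mu_R-H(f)\right|&=\left|\int_{\Ag}\left(\frac{N_R}{V(R)}-1\right)\bigl(\log\|f\|-H(f)\bigr)d\mu\right|\\
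&\ll kV(R)^{-1/2}.
\end{split}
\end{equation}
We choose $R$ and $R'$ with $V(R)=2g^6$ and $V(R')=g^6$, and we put $s=2^{1/d}$. The map $X+iY\mapsto X+isY$ sends $\mu_R$ to $\mu_{R'}$. For $\rho\le R$ we have $h_f(Y)\ge R^{-2/g}h_f(Y_0)$. Integrating Lemma \ref{convex} against $\mu_R$ and using (\ref{average}) for $R$ and $R'$, we get
$$2\pi(s-1)R^{-2/g}W(f)\le\tfrac{kg}2\log s+O(kg^{-3}).$$
Since $s-1\ge\log s\gg g^{-2}$, it follows that
$$W(f)\le\frac{kg}{4\pi}R^{2/g}\left(1+O(g^{-2})\right)=(2g^6)^{1/d}g\,\delta_g\,k\left(1+O(g^{-2})\right).$$
The $d$-th power of the last factor is bounded, so this is the asserted inequality.

The inequality between the arithmetic and the geometric mean gives $\tr(TY)\ge g\det(T)^{1/g}$ if $\det Y=1$. Hence,
\begin{equation}\label{amgm}
W(f)\ge g\min_{a(T)\neq0}\det(T)^{1/g}.
\end{equation}
By Proposition \ref{lower} the supremum of $W(f)/k$ is at least $g\delta_g$.
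\end{proof}

\subsection{The determinant and the dyadic trace}
Corollary \ref{cordet} follows from Theorem \ref{main}, inequality (\ref{amgm}), Proposition \ref{lower} and Lemma \ref{classes}.

\begin{proof}[Proof of Corollary \ref{cordyadic}]
By the definition of $w$ we have
$$h_f(Y)\ge m(Y)\inf_{a(T)\ne0}w(T).$$
Formula (\ref{sublattice}) for $j=1$ shows that $m(Y)\le x$ holds on a set of measure at most $x^{g/2}/(g\xi_g)$. This tends to $0$ for $x=(1-\varepsilon)g/(2\pi e)$. Thus, $\int m\,d\nu\ge(1-o(1))g/(2\pi e)$, and Theorem \ref{main} gives the upper bound. On the other hand, $m(Y)\le\gamma_g\det(Y)^{1/g}$ implies $w(T)\ge g\det(T)^{1/g}/\gamma_g$. The lower bound now follows from Proposition \ref{lower}.
\end{proof}

\section{The case of the trace}\label{sectrace}
We deduce Theorem \ref{thmtrace} from Theorem \ref{main} and a statement about bases of random lattices. By a random lattice we mean a point of $\SL_g(\R)/\SL_g(\Z)$ with its invariant probability measure, and $\mathbb E$ denotes the corresponding mean. For a tuple $b=(b_1,\dots,b_i)$ of vectors in $\R^g$ we write $\Sigma(b)=\sum_lb_l\tp{b_l}$. We fix $0<\varepsilon\le1/2$ and let $g\to\infty$. The terms $o(1)$ may depend on $\varepsilon$.

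\begin{Pro}\label{bases}
With probability $1-o(1)$, a random lattice carries a probability measure on the set of its bases $b$ for which the mean of $\Sigma(b)$ is at most $(1+O(\varepsilon))\frac g{2\pi e}1_g$.
\end{Pro}

The proof occupies the next two subsections.

\subsection{Short primitive systems}
A tuple $b$ in a lattice $\Lambda$ is called primitive if it extends to a basis. Let $b=(b_1,\dots,b_i)$ be linearly independent with $0\le i\le g-2$, and let $M$ be its $\Z$-span. A lattice $\Lambda$ of covolume $1$ in which $b$ is primitive is given by two data. The first is its projection $\bar\Lambda$ to $M^\perp$, which has covolume $1/\covol(M)$. The second is a homomorphism $\chi\colon\bar\Lambda\to M_\R/M$, such that the vectors of $\Lambda$ above $\bar x$ are $\bar x+\chi(\bar x)$.

Let $P_b$ be the law of $\Lambda$ if $\bar\Lambda$ is a rescaled random lattice and $\chi$ is uniform. The group $\SL_g(\Z)$ is transitive on primitive $i$-tuples, and the unfolding in Siegel's mean value theorem \cite{Sie45} gives
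\begin{equation}\label{palm}
\prod_{l=0}^{i-1}\zeta(g-l)\cdot\mathbb E\sum_{b\text{ primitive}}F(\Lambda,b)=\int_{(\R^g)^i}\int F(\Lambda,b)\,dP_b(\Lambda)\,db.
\end{equation}

Let $\psi_0$ be the centred Gaussian density on $\R^g$ with covariance $\sigma^21_g$, where $\sigma^2=(1+\varepsilon)/(2\pi e)$. Let $\psi$ be its restriction to the shell
$$\bigl||x|^2/(g\sigma^2)-1\bigr|\le\varepsilon/4,$$
normalised to have integral $1$. The complement of the shell has exponentially small mass, so $\psi\le2^{1/g}\psi_0$ for large $g$. On the shell we have
\begin{equation}\label{flat}
\psi_0\le\left(e^{\varepsilon/4}/(1+\varepsilon)\right)^{g/2}\le e^{-\varepsilon g/8}.
\end{equation}
We denote by $\mathbb E_i$ the mean over pairs $(\Lambda,b)$, where $b_1,\dots,b_i$ are independent with density $\psi$ and $\Lambda$ has law $P_b$. Further, we define
$$Z_i(F)(\Lambda)=\prod_{l=0}^{i-1}\zeta(g-l)\sum_{b\text{ primitive}}F(\Lambda,b)\,\psi(b_1)\cdots\psi(b_i).$$
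Then (\ref{palm}) reads $\mathbb EZ_i(F)=\mathbb E_iF$.

\begin{Lem}\label{step}
Let $0\le i\le g-3$, and let $\varphi$ be a real measurable function with $|\varphi|\le1$ on the shell. Then the sum
$$S_\varphi(\Lambda,b)=\zeta(g-i)\sum_{x\,:\,(b,x)\text{ primitive}}\psi(x)\varphi(x)$$
satisfies $\mathbb E_i\left|S_\varphi-\int\psi\varphi\right|^2\ll e^{-\varepsilon g/8}$ for large $g$.
\end{Lem}
\begin{proof}
First we fix $b$. The tuple $(b,x)$ is primitive if and only if the projection $\bar x$ is a primitive vector of $\bar\Lambda$. Averaging over $\chi$ and applying Siegel's formula to $\bar\Lambda$ shows that $S_\varphi$ has mean $\int\psi\varphi$.

Consider the terms $(x,x')$ of $S_\varphi^2$. If $\bar x'\neq\pm\bar x$, the projections are linearly independent, so $\chi(\bar x)$ and $\chi(\bar x')$ are independent and uniform. By Rogers' formula \cite{Rog55}, linearly independent pairs of primitive vectors in a random lattice of rank $m\ge3$ have constant mean density $\zeta(m)^{-2}$. Hence, these terms contribute exactly $(\int\psi\varphi)^2$. In the other terms $x'=\pm(x+v)$ with $v\in M$. By (\ref{flat}), the variance of $S_\varphi$ is therefore at most
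\begin{align*}
2\zeta(g-i)\sum_{v\in M}\int\psi(x)\psi(x+v)\,dx&\ll e^{-\varepsilon g/8}\sum_{v\in M}\int\sqrt{\psi_0(x)\psi_0(x+v)}\,dx\\
&=e^{-\varepsilon g/8}\sum_{v\in M}e^{-|v|^2/(8\sigma^2)}.
\end{align*}

Now we average over $b$. At the cost of a factor $2$ we may take the $b_l$ to have density $\psi_0$. Then the mean of the last sum is
$$\sum_{c\in\Z^i}\left(1+\tfrac14|c|^2\right)^{-g/2}=\frac1{\Gamma(g/2)}\int_0^\infty\vartheta(t)^i\,t^{g/2-1}e^{-t}dt,$$
where $\vartheta(t)=\sum_{a\in\Z}e^{-ta^2/4}\le1+4/\sqrt t$. The range $t\le\sqrt g$ contributes at most $\sqrt g(g^{1/4}+4)^g/\Gamma(g/2)=o(1)$. The range $t\ge\sqrt g$ contributes at most $\vartheta(\sqrt g)^g=1+o(1)$.
\end{proof}

From now on we write $n=g-2$.

\begin{Lem}\label{systems}
With probability $1-o(1)$ we have $Z_n(1)=1+o(1)$ and $Z_n(\Sigma)\le(1+\varepsilon)g\sigma^21_g$.
\end{Lem}
\begin{proof}
Let $\varphi$ be as in Lemma \ref{step} and $F=\varphi(b_1)$. We have $Z_1(F)=S_\varphi$, formed for $i=0$, and $Z_{i+1}(F)=Z_i(FS_1)$ for $1\le i<n$. Thus,
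$$\mathbb E|Z_{i+1}(F)-Z_i(F)|\le\mathbb E_i|S_1-1|\ll e^{-\varepsilon g/16}.$$
Summing over $i$ gives $\mathbb E|Z_n(F)-\int\psi\varphi|\ll ge^{-\varepsilon g/16}$. We apply this to $\varphi=1$ and to the $g^2$ entries of $x\tp{x}/g$. By symmetry, $Z_n(\Sigma)=nZ_n(b_1\tp{b_1})$. By rotation invariance, $\int x\tp{x}\,\psi(x)dx$ is a scalar matrix, and it is at most $(1+\varepsilon/4)\sigma^21_g$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Completion to a basis}
We call a pair $(\Lambda,b)$ with $b=(b_1,\dots,b_n)$ good if there is a probability measure on the pairs $(b_{g-1},b_g)$ completing $b$ to a basis of $\Lambda$, such that the mean of $\Sigma(b_{g-1},b_g)$ is at most $4\varepsilon^2\Sigma(b)+1_g$.

\begin{Lem}\label{completion}
Under the law defining $\mathbb E_n$, the pair $(\Lambda,b)$ is good with probability $1-o(1)$.
\end{Lem}
\begin{proof}
For independent vectors with density $\psi_0$, the variable $\covol(M)^2/\sigma^{2n}$ is a product of independent $\chi^2$-variables with $3,\dots,g$ degrees of freedom. Hence, $\mathbb E_n\covol(M)^{-2}\le2\sigma^{-2n}/n!$, and $\covol(M)\ge g^{g/3}$ with probability $1-o(1)$. The lattice $\bar\Lambda$ is a rescaled random lattice of rank $2$. With probability $1-o(1)$ it therefore has a basis $e_1,e_2$ of vectors of length at most $g^{1-g/6}$. We fix $b$, $\bar\Lambda$ and such a basis. We identify $M_\R/M$ with $(\R/\Z)^n$ by the matrix $B$ with columns $b_1,\dots,b_n$. Then $x=\chi(e_1)$ and $y=\chi(e_2)$ are independent and uniform.

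Put $p=\varepsilon^n$ and $J=\lceil p^{-3}\rceil$. For any pair $(x,y)$ in the torus, let $\mathcal J(x,y)$ be the set of $1\le j\le J$ for which $x+jy$ has a representative $t_j\in[-\varepsilon/2,\varepsilon/2]^n$. We call $(x,y)$ regular if
$$\#\mathcal J(x,y)\ge\tfrac12Jp\qquad\text{and}\qquad\sum_{j\in\mathcal J(x,y)}t_j\tp{t_j}\le\tfrac13Jp\varepsilon^21_n.$$
For a uniform pair, the points $x+jy$ are uniform and pairwise independent. So the cardinality has mean $Jp$ and variance at most $Jp$. The matrix has mean $\frac1{12}Jp\varepsilon^21_n$, and its variance in the Hilbert--Schmidt norm is at most $Jp(n\varepsilon^2/4)^2$. By Chebyshev's inequality, a uniform pair is irregular with probability at most $(n^2+4)/(Jp)\le(n^2+4)p^2$.

For each $j$ the pair $(y,x+jy)$ is uniform as well. By Markov's inequality, with probability at least $1-7(n^2+4)p=1-o(1)$, the pair $(x,y)$ is regular and $(y,x+jy)$ is irregular for at most $Jp/6$ values of $j$. Assume that this happens. Then at least $Jp/3$ elements $j\in\mathcal J(x,y)$ give a regular pair $(y,x+jy)$. We choose one of them uniformly, and then we choose $j'\in\mathcal J(y,x+jy)$ uniformly.

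The vectors $e_1'=e_1+je_2$ and $e_2'=e_2+j'e_1'$ form a basis of $\bar\Lambda$. Their lengths are at most $3J^2g^{1-g/6}$, which is less than $1/2$ for large $g$. By construction, $\chi(e_1')$ and $\chi(e_2')$ have representatives $t$ and $t'$ such that the means of $t\tp{t}$ and $t'\tp{t'}$ are at most $\varepsilon^21_n$. The vectors $b_{g-1}=e_1'+Bt$ and $b_g=e_2'+Bt'$ complete $b$ to a basis, and
$$\Sigma(b_{g-1},b_g)\le2B\left(t\tp{t}+t'\tp{t'}\right)\tp{B}+2\Sigma(e_1',e_2').$$
Since $B\tp{B}=\Sigma(b)$, the pair $(\Lambda,b)$ is good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bases}]
Let $F$ be the indicator function of the good pairs. By Lemma \ref{completion} we have $\mathbb EZ_n(1-F)=o(1)$. So with probability $1-o(1)$ the conclusions of Lemma \ref{systems} hold and $Z_n(F)=1+o(1)$. In such a lattice we choose a primitive $n$-tuple with probability proportional to $F(\Lambda,b)\psi(b_1)\cdots\psi(b_n)$, and we complete it as in the definition of a good pair. The mean of $\Sigma$ over the resulting bases is at most
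$$(1+4\varepsilon^2)\frac{Z_n(\Sigma)}{Z_n(F)}+1_g\le(1+O(\varepsilon))\frac g{2\pi e}1_g$$
for large $g$.
\end{proof}

\subsection{The trace bound}
\begin{proof}[Proof of Theorem \ref{thmtrace}]
If $\Lambda=A\Z^g$ is a random lattice, then $Y=(\tp{A}A)^{-1}$ has law $\nu$. The bases $b$ of $\Lambda$ are the columns of the matrices $AU$ with $U\in\GL_g(\Z)$, and $\Sigma(b)=AU\tp{U}\tp{A}$. By Proposition \ref{bases}, for all $Y$ in a set of measure $1-o(1)$ there is a probability measure on $\GL_g(\Z)$ for which the mean of $U\tp{U}$ is at most $\ell Y$, where $\ell=(1+O(\varepsilon))g/(2\pi e)$.

Let $t(f)$ be the least trace of an element of the support of $f$. For any $T$ in the support we have $\tr(TU\tp{U})=\tr(T[U])\ge t(f)$. Averaging over $U$ gives $\ell h_f(Y)\ge t(f)$ for all these $Y$. Theorem \ref{main} now yields, uniformly in $f$,
$$t(f)\le(1+o(1))\,\ell\,W(f)\le(1+O(\varepsilon)+o(1))\frac{g^2\delta_g}{2\pi e}k.$$
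As $\varepsilon$ is arbitrary, this matches the lower bound in Proposition \ref{lower}. By (\ref{defdelta}) we conclude that
$$c_g(\tr)\sim\frac{g^2\delta_g}{2\pi e}\sim e^{-7/4}\left(\frac g{2\pi}\right)^{5/2}.\qedhere$$
\end{proof}

\begin{Rem}
The upper bounds for the trace, the determinant and the dyadic trace extend to a subgroup $\Gamma\subseteq\Gamma_g$ of finite index, with $k$ replaced by $[\Gamma_g:\Gamma]k$. Indeed, every index in the support of the norm $\prod_{\gamma\in\Gamma\backslash\Gamma_g}f|_k\gamma$ is the sum of an index of $f$ and a positive semi-definite matrix.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{BG26} Bakker, B.; Grushevsky, S.: \emph{The asymptotic slopes of $\overline{\mathcal M}_g$ and $\overline{\mathcal A}_g$}. Preprint, arXiv:2612.02343 (2026).
\bibitem{Eic75} Eichler, M.: \emph{\"Uber die Anzahl der linear unabh\"angigen Siegelschen Modulformen von gegebenem Gewicht}. Math. Ann. {\bf 213}, 281--291 (1975).
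\bibitem{How82} Howe, R.: \emph{On a notion of rank for unitary representations of the classical groups}. In: Harmonic analysis and group representations, pp. 223--331. Liguori, Naples (1982).
\bibitem{Hua63} Hua, L. K.: \emph{Harmonic analysis of functions of several complex variables in the classical domains}. Transl. Math. Monogr. {\bf 6}, Amer. Math. Soc., Providence (1963).
\bibitem{KY21} Kelmer, D.; Yu, S.: \emph{The second moment of the Siegel transform in the space of symplectic lattices}. Int. Math. Res. Not., no. 8, 5825--5859 (2021).
\bibitem{Kim22} Kim, S.: \emph{Mean value formulas on sublattices and flags of the random lattice}. J. Number Theory {\bf 241} (2022), arXiv:2005.10874.
\bibitem{Kit84} Kitaoka, Y.: \emph{Dirichlet series in the theory of Siegel modular forms}. Nagoya Math. J. {\bf 95}, 73--84 (1984).
\bibitem{Maa71} Maa{\ss}, H.: \emph{Siegel's modular forms and Dirichlet series}. Lecture Notes in Math. {\bf 216}, Springer, Berlin (1971).
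\bibitem{Min05} Minkowski, H.: \emph{Diskontinuit\"atsbereich f\"ur arithmetische \"Aquivalenz}. J. Reine Angew. Math. {\bf 129}, 220--274 (1905).
\bibitem{Mum77} Mumford, D.: \emph{Hirzebruch's proportionality theorem in the non-compact case}. Invent. Math. {\bf 42}, 239--272 (1977).
\bibitem{Oh02} Oh, H.: \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}. Duke Math. J. {\bf 113}, no. 1, 133--192 (2002).
\bibitem{Pfi25} Pfitscher, R.: \emph{Integrability of Siegel transforms and an application}. Preprint, arXiv:2511.15568 (2025).
\bibitem{PY00} Poor, C.; Yuen, D. S.: \emph{Linear dependence among Siegel modular forms}. Math. Ann. {\bf 318}, 205--234 (2000).
\bibitem{RW15} Richter, O. K.; Westerholt-Raum, M.: \emph{Sturm bounds for Siegel modular forms}. Res. Number Theory {\bf 1} (2015), arXiv:1501.07733.
\bibitem{Rog55} Rogers, C. A.: \emph{Mean values over the space of lattices}. Acta Math. {\bf 94}, 249--287 (1955).
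\bibitem{Ron74} Ronkin, L. I.: \emph{Introduction to the theory of entire functions of several variables}. Transl. Math. Monogr. {\bf 44}, Amer. Math. Soc., Providence (1974).
\bibitem{Sie39} Siegel, C. L.: \emph{Einf\"uhrung in die Theorie der Modulfunktionen $n$-ten Grades}. Math. Ann. {\bf 116}, 617--657 (1939).
\bibitem{Sie43} Siegel, C. L.: \emph{Symplectic geometry}. Amer. J. Math. {\bf 65}, 1--86 (1943).
\bibitem{Sie45} Siegel, C. L.: \emph{A mean value theorem in geometry of numbers}. Ann. of Math. (2) {\bf 46}, 340--347 (1945).
\bibitem{Tai82} Tai, Y.-S.: \emph{On the Kodaira dimension of the moduli space of abelian varieties}. Invent. Math. {\bf 68}, 425--439 (1982).
\bibitem{Thu98} Thunder, J. L.: \emph{Higher-dimensional analogs of Hermite's constant}. Michigan Math. J. {\bf 45}, no. 2, 301--314 (1998).
\end{thebibliography}
\end{document}
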